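\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\Zh}{\mathbb{Z}[\tfrac12]}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\sym}{\mathrm{sym}}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\KR}{KR}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Hom}{Hom}

\title{Real Topological Cyclic Homology and the Simple Oozing Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

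\begin{document}

\begin{abstract}
The surgery obstructions of closed oriented manifolds with finite fundamental group are governed by two families of universal homomorphisms. We determine which of them can be non-zero for surgery up to simple homotopy equivalence. The signature homomorphisms vanish in all positive degrees. The Arf homomorphism of degree $j$ is non-zero for some finite group if and only if $j$ has at most two non-zero binary digits. For $2$-groups we describe the kernels of the Arf homomorphisms in odd degrees, and of their $2$-adic versions in all degrees, in terms of tori and Klein bottles. The proofs rest on the real topological cyclic homology of spherical group rings.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In this paper we decide in which codimensions a surgery problem over a closed oriented manifold with finite fundamental group $\pi$ can carry an obstruction to simple homotopy equivalence. Such obstructions lie in the image of the assembly map
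\[
A^s\colon H_n(B\pi;L(\Z))\to L^s_n(\Z\pi).
\]
By work of Wall \cite{Wa76} and Taylor--Williams \cite{TW}, the $2$-localization of $L(\Z)$ splits into Eilenberg--MacLane spectra, and the obstruction of a normal map is obtained by evaluating universal homomorphisms
\[
\mathcal I^s_j\colon H_j(\pi;\Z_{(2)})\to L^s_j(\Z\pi)_{(2)},\qquad
\kappa^s_j\colon H_j(\pi;\Z/2)\to L^s_{j+2}(\Z\pi)_{(2)}
\]
on explicit characteristic classes. They measure the contributions of signatures and Arf invariants in codimension $j$. The oozing problem asks for which $j$ they can be non-zero.

There are versions $\mathcal I'_j,\kappa'_j$ in the weakly simple groups $L'_*$, where torsions in $SK_1(\Z\pi)$ are allowed, and versions $\mathcal I^h_j,\kappa^h_j$ in $L^h_*$. For these the problem was solved by Hambleton--Milgram--Taylor--Williams \cite[Theorem A]{HMTW}; see also \cite{Mi}. They proved that $\mathcal I'_j=0$ for $j>0$, that $\kappa'_j=0$ unless $j\le 3$ or $j$ is a power of $2$, and that $\kappa'_{2^r}$ is determined by $\kappa'_4$ for $r\ge2$. Recently, Hambleton and Ünlü \cite{HU} found a group with $\kappa'_4\neq0$, and groups for which $\kappa^s_2$ and $\kappa^h_2$ have different kernels. They record that the simple homomorphisms are known for abelian, dihedral, semidihedral and quaternion groups, and that no general computation is available. The obstacle is $SK_1(\Z\pi)$, which is not detected on such groups.

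Our starting point is Høgenhaven's description \cite{Ho} of the real topological cyclic homology of $\mathbb S[\pi]$ by means of the dihedral bar construction and its power map, which refines the calculation of Bökstedt--Hsiang--Madsen \cite{BHM}. For a $2$-group, it identifies the cofiber of the assembly map, together with its involution, in terms of the non-contractible free loops in $B\pi$. We transport this information to $L$-theory along the fiber of the cyclotomic trace.

The paper is organized as follows. In Section 1 we realize quadratic $L$-theory as the geometric fixed points of a real structure on the fiber of the trace. In Section 2 we apply Høgenhaven's calculation and find the $2$-adic obstructions. Section 3 treats the integral obstructions in odd dimensions, using the congruence subgroup property. Section 4 treats even dimensions, where we combine Morita invariance with the instability of Steenrod operations. The results are assembled in Section 5, and the groups used as examples are constructed in the appendix.

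We now state the results. Let $\alpha(j)$ be the number of ones in the binary expansion of $j$.

\begin{bigthm}
Let $j\ge0$.
\begin{enumerate}
\item If $j>0$, then $\mathcal I^s_j=0$ for every finite group.
\item If $\alpha(j)\ge3$, then $\kappa^s_j=0$ for every finite group.
\item If $\alpha(j)\le2$, then $\kappa^s_j\ne0$ for some finite $2$-group.
\end{enumerate}
\end{bigthm}

Thus the codimensions $5,6,9,10,12,17,\dots$ occur for simple homotopy equivalence, although they do not occur for homotopy equivalence.

Let $\bar\kappa^s_j$ be the composite of $\kappa^s_j$ with the map to $L^s_{j+2}(\Z_2\pi)$, where $\Z_2$ is the ring of $2$-adic integers. Let $\chi$ be the antipode of the Steenrod algebra, and define $s_i\colon H_j(\pi;\Z/2)\to H_i(\pi;\Z/2)$ by
\[
\langle u,s_i(x)\rangle=\langle \chi(\Sq^{j-i})u,x\rangle .
\]
We write $\beta$ for the integral Bockstein. A \emph{torus class} or \emph{Klein class} is the image of the fundamental class under a map from the torus or the Klein bottle to $B\pi$, the latter with mod $2$ coefficients.

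\begin{bigthm}
Let $\pi$ be a finite $2$-group, let $j\ge2$, and let $x\in H_j(\pi;\Z/2)$.
\begin{enumerate}
\item If $j$ is even, then $\bar\kappa^s_j(x)=0$ if and only if $s_2(x)$ is a sum of torus classes and Klein classes.
\item If $j$ is odd, then $\bar\kappa^s_j(x)=0$ if and only if $\beta s_3(x)\in H_2(\pi;\Z)$ is a sum of torus classes.
\end{enumerate}
\end{bigthm}

This extends the calculation of $\bar\kappa^s_2$ on integral classes by Milgram and Oliver, which is recalled in \cite{HU}. It disagrees with \cite[Theorem B(ii)]{HU} in the version of February 2026, according to which $\bar\kappa^s_j$ vanishes unless $j$ is a power of $2$. The argument given there applies a detection theorem for the weakly simple groups. That theorem does not cover the contribution of $SK_1(\Z_2\pi)$, which is where our classes lie. We make no use of that statement.

\begin{bigthm}
Let $\pi$ be a finite $2$-group and let $x\in H_j(\pi;\Z/2)$.
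\begin{enumerate}
\item If $j\ge3$ is odd, then $\kappa^s_j(x)=0$ if and only if $\kappa'_j(x)=0$ and $\beta s_3(x)$ is a sum of torus classes. The first condition is automatic for $j\ge5$.
\item If $j\ge8$ is divisible by $4$, then $\kappa^s_j(x)=\kappa^s_4(\theta_*x)$, where $\theta_*$ is dual to $\chi(\Sq^{j-4}+\Sq^{j-5}\Sq^1)$.
\end{enumerate}
\end{bigthm}

We do not determine the kernel of the integral homomorphism $\kappa^s_j$ when $j$ is even and $\alpha(j)\le2$. In these degrees our results are the non-vanishing, the $2$-adic kernel, and the reduction to $\kappa^s_4$ when $4$ divides $j$.

\medskip
From now on $\pi$ is a finite $2$-group, and all spectra and $L$-groups are localized at $2$. Homology and cohomology have coefficients in $\Z/2$ unless others are shown, $H$ is the corresponding spectrum, and $L=L(\Z)$. The group of order $2$ that acts by duality is denoted $G$, and $\sigma$ is its sign representation. We write $M^\vee=\Hom(M,\Q/\Z)$. We often use the following consequence of Serre's calculation of the cohomology of Eilenberg--MacLane spaces.
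\begin{itemize}
\item[(U)] A stable operation with values in degree $j$ vanishes on all $i$-dimensional classes of spaces if $\alpha(j)>i$. It vanishes on reductions of $3$-dimensional integral classes if $\alpha(j)>2$.
\end{itemize}

\section{The fiber of the trace}

We first recall the facts from hermitian $K$-theory that we need. A $G$-spectrum $Y$ consists of an underlying spectrum $Y^e$ with $G$-action, a geometric fixed point spectrum $Y^{gG}$, and a map $Y^{gG}\to (Y^e)^{tG}$. It is Borel complete if this map is an equivalence. Our underlying spectra are bounded below, and we always replace them by their $2$-completions. This does not change the Tate construction \cite[Lemma I.2.9]{NS}.

For a ring with involution $\Lambda$, let $\KR(\Lambda)$ be its quadratic real $K$-theory \cite{C2}. The underlying spectrum is connective $K$-theory, and the geometric fixed points are projective quadratic $L$-theory. It is a module over the symmetric theory $\KR^{\sym}(\Z)$ by \cite{C4}. The functor $\pi\mapsto\KR(A\pi)$ extends additively to finite bisets that are free on one side. It therefore has an assembly map which commutes with homomorphisms and with transfers, and so do the functors built from it below.

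For $A=\Z$ or $\Z_2$, let $W(A\pi)$ be the Borel complete $G$-spectrum obtained from the cofiber of the $K$-theory assembly map by killing the homotopy groups above degree $1$. These groups are $\widetilde K_0(A\pi)$ and $\Wh(A\pi)=K_1(A\pi)/(A^\times\times\pi^{\mathrm{ab}})$. The Rothenberg sequences are induced by the map $L\to K^{tG}$ of Weiss and Williams \cite{WW}. Thus
\[
L^s(A\pi)=\fib\big(\KR(A\pi)\to W(A\pi)\big)^{gG},
\]
and the simple assembly map is the canonical lift of the assembly map to this fiber.

We write $\TC$ for $2$-typical topological cyclic homology, and $F$ for the fiber of the trace $K\to\TC$. Reflection of the cyclic bar construction identifies each of the lax monoidal additive invariants $\TC^n$ with its composite with $(-)^{\mathrm{op}}$. Since $K$-theory is initial among such invariants \cite{BGT}, the trace is a multiplicative map of spectra with $G$-action. On $\TC(\mathbb S[\pi])$ this is the dihedral action of \cite{Ho}.

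The next proposition is a case of a relation between $L$-theory and $F^{tG}$ proposed by Weiss and Williams. A general form has been announced by Harpaz, Nikolaus and Shah; see the introduction of \cite{DMP}. We prove what we need directly, borrowing from \cite{HMTW} the device of a quadratic extension.

\begin{prop}\label{fiber}
For $A=\Z$ or $\Z_2$ there is a natural map of $\KR^{\sym}(\Z)$-modules $\bF(A\pi)\to\KR(A\pi)$ which is an equivalence on geometric fixed points, and whose underlying map is $F(A\pi)\to K(A\pi)$. The $G$-spectrum $\bF(\Z_2\pi)$ is Borel complete, and its underlying spectrum is $\Sigma^{-2}H\Z_2$ with the trivial action.
\end{prop}

\begin{proof}
Let $R$ be the ring of Witt vectors of $\F_4$, with the Galois involution. The ring $\pi_0\TR(R)$ is local and $G$ acts non-trivially on its residue field, so it contains an element of trace $1$. Hence the homotopy groups of the connective module $\TR(R\pi)$ have no Tate cohomology, and $\TC(R\pi)^{tG}=0$. The trace therefore extends uniquely to a map $\KR(R\pi)\to EG_+\wedge\TC(R\pi)$.

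Quadratic $L$-groups of complete semilocal rings do not change on dividing by the radical \cite{Wa73}. Both $L_*(\F_4)$ and $L_*(\F_2)$ are $\Z/2$ in even degrees and zero in odd degrees. The transfer takes a form of rank one to a form of Arf invariant one. So the transfer $L(R\pi)\to L(\Z_2\pi)$ is an equivalence, and $\KR(\Z_2\pi)$ is the pushout of $\KR(R\pi)$ along $EG_+\wedge K(R\pi)\to EG_+\wedge K(\Z_2\pi)$. We obtain natural maps
\[
\KR(\Z\pi)\to\KR(\Z_2\pi)\to EG_+\wedge\TC(\Z_2\pi)\simeq EG_+\wedge\TC(\Z\pi),
\]
and we let $\bF(\Z\pi)$ and $\bF(\Z_2\pi)$ be the fibers of the maps to the last term.

For a $\Z_2$-order $\Lambda$, the map $F(\Lambda)\to F(\Lambda/\mathrm{rad})$ is an equivalence. This holds for maximal orders by \cite{HM,SY}, and follows in general from excision \cite{GH} and nil-invariance \cite{DGM}. For a finite field of characteristic $2$ we have $K=H\Z_2$ and $F=\Sigma^{-2}H\Z_2$, where the last group is the cokernel of $1-\mathrm{Frob}$ on the Witt vectors. In particular, the transfer $F(R\pi)\to F(\Z_2\pi)$ is an equivalence. Finally,
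\[
L(\F_4)\to K(\F_4)^{tG}\simeq F(\F_4)^{tG}
\]
is an equivalence, since it is given by the rank modulo $2$. This proves Borel completeness. The action on $\Z_2$ is trivial because the $L$-groups are concentrated in even degrees.
\end{proof}

We put
\[
\bF^s(A\pi)=\fib(\bF(A\pi)\to W(A\pi)),\qquad \bF^{\rel}(\pi)=\fib(\bF(\Z\pi)\to\bF(\Z_2\pi)).
\]
The second is also the fiber of $\KR(\Z\pi)\to\KR(\Z_2\pi)$. For a $\Zh$-algebra with involution $\Lambda$, let $N(\Lambda)$ be the fiber of $\KR(\Lambda)\to\KR(\Lambda\otimes\Q_2)$.

\begin{lemma}\label{rel}
\begin{enumerate}
\item The cofiber of $\bF^{\rel}(\pi)\to N(\Zh\pi)$ is Borel complete, with underlying homotopy in degrees $\le0$.
\item The spectrum $K^{\rel}=\bF^{\rel}(1)^e$ is connective. It has $\pi_0=\Z_2^\times/{\pm1}\cong\Z_2$, on which $G$ acts by inversion, and $\pi_1=0$.
\item The homotopy groups of $L^{\rel}=\bF^{\rel}(1)^{gG}$ are $\Z_{(2)},0,0,\Z/2$ in degrees $0,1,2,3$ modulo $4$.
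\end{enumerate}
\end{lemma}

\begin{proof}
The categories of perfect $2$-power torsion complexes over $\Z\pi$ and $\Z_2\pi$ agree. By localization \cite{C2}, the map in (1) becomes an equivalence when we restrict to complexes whose classes in $K_0$ are integral. By cofinality \cite{C4}, this restriction changes $\KR$ by a Borel complete spectrum concentrated in degree $0$.

Part (2) holds because $\{-1,-1\}$ generates the $2$-completion of $K_2(\Z_2)$. For (3), the map $L_*(\Z)\to L_*(\Z_2)$ is zero in degree $0$ and bijective in degree $2$.
\end{proof}

\section{Spherical group rings and the $2$-adic obstructions}

In this section we prove Theorem B. Let $X=B\pi$, and let $T\subset H_2(\pi;\Z)$ be the subgroup generated by the torus classes. It is also generated by the images of the homology of abelian subgroups. Let $D$ be the complex obtained from $X\wedge H\Z_2$ by killing $T$ and all homology above degree $2$, with the trivial $G$-action. Let $P$ be the free $\Z_2$-module on the non-trivial conjugacy classes of $\pi$, with $G$ acting by $[g]\mapsto-[g^{-1}]$.

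Write $W=W(\Z_2\pi)=\Sigma H\Wh(\Z_2\pi)$. By Proposition \ref{fiber}, the reduced part of $\bF^s(\Z_2\pi)$ is the Borel complete spectrum $\Sigma^{-1}W$. The reduced simple assembly map is therefore determined by a map $X\wedge\Sigma^{-2}H\Z_2\to\Sigma^{-1}W$ of spectra with $G$-action.

\begin{prop}\label{dihedral}
The double suspension of this map factors through $D$, and there is a natural cofiber sequence of spectra with $G$-action
\[
\Sigma HP\xrightarrow{\ \partial\ } D\longrightarrow \Sigma W .
\]
On $\pi_1$, the map $\partial$ takes $[g]$ to a unit multiple of $g\in H_1(\pi;\Z)$.
\end{prop}

\begin{proof}
Let $\mathcal L$ be the dihedral bar construction on $\pi$, a model for the free loop space of $X$, and let $\Delta$ be its squaring map. By \cite[Theorems 4.2 and 4.4]{Ho}, there is a cofiber sequence of $2$-complete spectra with $G$-action
\[
\fib\big(\Delta-1\colon \Sigma^\infty\mathcal L_+\to\Sigma^\infty\mathcal L_+\big)\to\TC(\mathbb S[\pi])\to\Sigma^\sigma(\Sigma^\infty\mathcal L_+)_{h\mathbb T},
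\]
where $\mathbb T$ is the circle group. The assembly map is induced by the inclusion of the constant loops $X\subset\mathcal L$. Since $\pi$ is a $2$-group, $\Delta$ is nilpotent on $\mathcal L/X$. So the cofiber of the assembly map is
\[
\Sigma^\sigma(\Sigma^\infty\mathcal L/X)_{h\mathbb T}.
\]
The remaining components of $\mathcal L$ are the classifying spaces of the centralizers of the elements $g\ne1$, and the reflection sends the component of $g$ to that of $g^{-1}$. Hence this cofiber has $\pi_1=P$, and its $\pi_2$ is generated by classes coming from abelian subgroups.

Let $\Wh^{\TC}$, $\Wh^K$ and $\Wh^F$ be the cofibers of the assembly maps for $\Z_2\pi$. The fiber of $\TC(\mathbb S[\pi])\to\TC(\Z\pi)$ has homotopy only in degrees $\ge2$ \cite{DGM}. So the two statements about $\pi_1$ and $\pi_2$ also hold for $\Wh^{\TC}$. Since $\Wh^F=\Sigma^{-1}X\wedge H\Z_2$, the cofiber sequence $\Wh^F\to\Wh^K\to\Wh^{\TC}$ gives an exact sequence
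\[
\pi_2\Wh^{\TC}\to H_2(\pi;\Z)\to\Wh(\Z_2\pi)\to P\to H_1(\pi;\Z)\to0 .
\]
By naturality, the image of the first map is contained in $T$. It equals $T$, because $\Wh(\Z_2\pi)$ is torsion free for abelian $\pi$. This gives the factorization and the cofiber sequence. The last statement follows from naturality and from the surjectivity of $P\to H_1(\pi;\Z)$ for cyclic groups.
\end{proof}

The exact sequence in the proof recovers Oliver's description of $\Wh(\Z_2\pi)$. By Wall's theorem, the torsion subgroup $H_2(\pi;\Z)/T$ is $SK_1(\Z_2\pi)$; see \cite[Chapters 6--8]{Ol}. What we need in addition is the equivariant comparison with the assembly map.

As a $\Z$-module, $(H\Z_2)^{tG}$ splits uniquely into copies of $H$ in even degrees. Therefore $\pi_nD^{tG}$ is the sum of the groups $H_i(D;\Z/2)$ with $i\equiv n$ modulo $2$. Explicitly,
\[
\pi_nD^{tG}=\begin{cases}H_2(\pi)/T& n\text{ even},\\ H_1(\pi)\oplus (H_2(\pi;\Z)/T)[2]& n\text{ odd},\end{cases}
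\]
where $[2]$ denotes the elements killed by $2$. The map from $H_3(\pi)$ to the last summand is $\beta$.

\begin{prop}\label{tate}
The map $\pi_nD^{tG}\to\pi_n(\Sigma W)^{tG}$ is injective for odd $n$. For even $n$ it is surjective, and its kernel is generated by the Klein classes.
\end{prop}

\begin{proof}
The group $\pi_n(\Sigma HP)^{tG}$ vanishes for odd $n$. For even $n$ it has a basis consisting of the classes $[g]\neq[1]$ such that $hgh^{-1}=g^{-1}$ for some $h$. It remains to show that $\partial[g]$ is the Klein class of the pair $(g,h)$.

By naturality we may assume that $\pi=\rho_m=\Z/2^m\rtimes\Z/2^m$, with generators $g$ and $h$. The class $\partial[g]$ comes from $\rho_{m'}$ for every $m'\geq m$. The inverse limit $\Z_2\rtimes\Z_2$ has the mod $2$ cohomology of the Klein bottle. So for large $m'$ the image of $H_2(\rho_{m'})\to H_2(\rho_m)$ is spanned by the Klein class. The Bockstein of $\partial[g]$ is $g$, which is non-zero in $H_1(\rho_m;\Z)$. Hence $\partial[g]$ is the Klein class.
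\end{proof}

For a space $Y$ and $n\equiv j+2$ modulo $4$, let $\iota_j\colon H_j(Y)\to H_n(Y;L)$ be induced by the summand $\Sigma^{n-j}H$ of $L$. Thus $\kappa^s_j=A^s\iota_j$. We use two properties of the splitting of \cite{TW}. Let $M\to Y$ be a closed oriented singular manifold with total Wu class $V$.
\begin{itemize}
\item[(S1)] The product of $[M]$ with the Milnor class $E_8\in L_0(\Z)$ lies in the integral summands, and its leading component is the fundamental class of $M$.
\item[(S2)] Modulo the integral summands, the product of $[M]$ with $\iota(x)$ is $\iota\big((V^2\cap[M])\times x\big)$.
\end{itemize}
The map $L\to L(\Z_2)\simeq(\Sigma^{-2}H\Z_2)^{tG}$ defines operations $\varsigma_i\colon H_n(Y;L)\to H_i(Y)$ for $i\equiv n$ modulo $2$.

\begin{prop}\label{sq}
The stable operation $\varsigma_i\iota_j$ is dual to $\chi(\Sq^{j-i})$.
\end{prop}

\begin{proof}
Let $\vartheta$ be the total homology operation defined by
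\[
\Sigma^2H\to L\to(\Sigma^{-2}H\Z_2)^{tG}\to(\Sigma^{-2}H)^{tG}=\textstyle\prod_k\Sigma^kH .
\]
Its components of even degree are the operations in question. The component of degree $0$ is the identity, and that of degree $1$ is the Bockstein.

The last two maps are linear over $MSO$, which acts on the target through $MSO\to L^{\sym}(\Z)\to K(\Z)^{tG}\to H^{tG}$. The integral summands map to zero by (S1). Applying (S2) to $\mathbb CP^2$ shows that all the summands $\Sigma^{4k+2}H$ define the same operation. In general, (S2) gives
\[
\vartheta\big((V^2\cap[M])\times x\big)=c(M)\times\vartheta(x)
\]
for a class $c(M)$ independent of $x$. Taking $x$ to be a point identifies $c(M)$. The classes $V^2\cap[M]$ span the reductions of integral classes. Hence $\vartheta(u\times x)=\vartheta(u)\times\vartheta(x)$ whenever $u$ is such a reduction.

It follows that $\vartheta$, as a functional on the dual Steenrod algebra, is multiplicative on the subalgebra $H_*(H\Z)$ and linear over it. The dual Steenrod algebra is free over $H_*(H\Z)$ on $1$ and the generator of degree $1$. So $\vartheta$ is determined by its component of degree $1$ and its values on squares. The latter are determined by the action on the generator $y\in H^2(\mathbb CP^\infty)$. The dual of $\chi(\Sq)$ has the same properties, and $\chi(\Sq)y=\sum_r y^{2^r}$. It therefore suffices to show that, for $j=2^{r+1}\ge4$, the operation dual to $\varsigma_2\iota_j$ does not vanish on $y$.

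Suppose that it does. Dividing Proposition \ref{dihedral} by $SK_1(\Z_2\pi)$, we see that the weakly simple $2$-adic homomorphism $\bar\kappa'_j$ factors through $\beta\varsigma_2\iota_j(x)\in H_1(\pi;\Z)$. The characters of this group are the classes in $H^2(\pi;\Z)$. So $\bar\kappa'_j$ would vanish for every $\pi$.

On the other hand, $\bar\kappa'_j$ is computed in \cite[Theorem A and 7.3]{HMTW}; see also \cite[Theorem E]{HU}. It is non-zero whenever there is a class $a\in H^1(\pi)$ which has $a^j\ne0$ and vanishes on all elements conjugate to their inverses. The value of $a^2$ on the Klein class of $(g,h)$ is $a(g)$, so Proposition \ref{groups} provides such a class. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Propositions \ref{dihedral} and \ref{sq}, $\bar\kappa^s_j(x)$ is the image in $(\Sigma W)^{tG}$ of $s_2(x)$ if $j$ is even, and of $(s_1(x),\beta s_3(x))$ if $j$ is odd. In the odd case $s_1(x)=0$ by (U). Now apply Proposition \ref{tate}.
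\end{proof}

\section{Odd dimensions}

In odd dimensions, the only information lost on passing to the weakly simple groups is $2$-adic.

\begin{prop}\label{odd}
For odd $n$, the map $L^s_n(\Z\pi)\to L'_n(\Z\pi)\oplus L^s_n(\Z_2\pi)$ is injective.
\end{prop}

\begin{proof}
By the Rothenberg sequence, an element of the kernel is the boundary of a class in the Tate cohomology of $SK_1(\Z\pi)$. The corresponding boundary map for $\Z_2\pi$ is injective by Proposition \ref{tate}. In view of the exact sequence
\[
0\to Cl_1(\Z\pi)\to SK_1(\Z\pi)\to SK_1(\Z_2\pi)\to0,
\]
the class is represented by a matrix $B$ with $[B]\in Cl_1(\Z\pi)$. Its boundary is the hyperbolic automorphism $h(B)=B\oplus (B^*)^{-1}$.

Let $U$ be the stable unitary group of the hyperbolic quadratic form of the relevant sign over $\Z\pi$, and let $EU$ be its elementary subgroup. The quotient $U/EU$ is abelian, and elements of $EU$ represent zero in $L^s_n(\Z\pi)$ \cite[Chapter 6]{Wa70}. So it suffices to show that the homomorphism $h\colon K_1(\Z\pi)\to U/EU$ vanishes on $Cl_1(\Z\pi)$.

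By \cite[Theorems 3.13 and 3.15]{Ol}, $Cl_1(\Z\pi)$ is a quotient of the congruence kernel
\[
C(\Q\pi)=\operatorname{coker}\Big(K_2(\Q\pi)\to\bigoplus_pK_2^c(\Q_p\pi)\Big).
\]
This is a sum over the simple factors of $\Q\pi$. A factor with a real splitting contributes zero. Any other factor contributes the roots of unity of its center, and the local term at any one finite place maps onto this group.

In a factor of the second kind, choose a self-adjoint primitive idempotent $\varepsilon$. Then $\varepsilon\Q\pi\varepsilon$ is a CM field or a totally definite quaternion algebra, with its standard involution. Let $k$ be a maximal subfield. It is a CM field, on which the involution is complex conjugation. Looking at a place of the center that splits in $k$, we see that $C(k)$ maps onto the contribution of the factor. Consequently $Cl_1(\Z\pi)$ is generated by classes which, for every sufficiently small ideal $J\subset\mathcal O_k$, are represented by $B+(1-\varepsilon)$ with $B\in SL_3(\mathcal O_k,J)$.

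Choose an ideal $J_0$, stable under conjugation, with $J_0\subset2\Z\pi$. The congruence subgroup $\Gamma(J_0)$ of $SU(3,3)(k)$ maps to $U$; the factor $2$ ensures that the quadratic refinement is preserved. The algebraic group $SU(3,3)$ is simply connected and quasi-split of rank $3$ over a totally real field. Hence $\Gamma(J_0)$ has finite abelianization, and every subgroup of finite index contains a congruence subgroup \cite{Ra,PR}. So the homomorphism $\Gamma(J_0)\to U/EU$ vanishes on $\Gamma(J)$ for small $J$. Since $h$ maps $SL_3(\mathcal O_k,J)$ into $\Gamma(J)$, the proof is complete.
\end{proof}

\section{Even dimensions}

In even dimensions we do not compute the contribution of $Cl_1(\Z\pi)$. Instead, we lift the obstructions to functors that depend only on $\Zh\pi$, and show that such functors receive very few natural transformations from homology.

\subsection{Morita invariant functors}
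Let $\Phi$ be a functor from $\Zh$-algebras with involution to abelian groups, which extends additively to bimodules with non-singular hermitian forms. Then $\Phi$ preserves finite products, is Morita invariant and has transfers, and conjugation by a unitary element acts trivially. We abbreviate $\Phi(\Zh\pi)$ to $\Phi(\pi)$. It is the sum of the groups $\Phi(\Zh\pi e)$ over the primitive central idempotents $e$ of $\Q\pi$, all of which lie in $\Zh\pi$. The reduction in the next proof is that of Roquette, as used in \cite{HTW}.

\begin{lemma}\label{rigid}
Let $j>0$ be even.
\begin{enumerate}
\item Let $\Theta\colon\Phi(\pi)^\vee\to H^j(\pi)$ be additive and natural for homomorphisms of finite $2$-groups. If $\Theta$ vanishes for the group of order $2$, then $\Theta=0$.
\item Let $\Theta\colon H_j(\pi;\Z)\to\Phi(\pi)$ be additive and natural for homomorphisms and transfers. Then $\Theta=0$.
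\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $|\pi|$, and consider one idempotent $e$ at a time. Let $V$ be the corresponding irreducible rational representation. If $V$ is not faithful, we pass to a quotient of $\pi$. So assume that $V$ is faithful.

Suppose first that $\pi$ has a normal subgroup $\Z/2\times\Z/2$. Its centralizer $\pi_0$ has index $2$, and $V$ is induced from an isotypic summand $V_0$. Let $\rho$ be the image of $\pi_0$ in $GL(V_0)$. It contains $-1$. The projections onto the two isotypic summands are given by elements of $\Zh\pi$. So $\Zh\pi e$ is the ring of $2\times2$ matrices over the image of $\Zh\rho$ in $\operatorname{End}(V_0)$. In case (2), it follows that the transfer to $\pi_0$ is injective on the summand of $e$, and we are done by induction.

In case (1), the homomorphism $\pi\to\rho\wr C_2$ identifies $\Zh\pi e$ with the factor of $\Zh[\rho\wr C_2]$ belonging to $V_0\oplus V_0$. Hence a character $\xi$ supported on $e$ is pulled back from a character $\tilde\xi$ supported on that factor. The cohomology of $\rho\wr C_2$ is detected on $\rho\times\rho$ and $\rho\times C_2$. On each irreducible constituent of $V_0\oplus V_0$, either of these subgroups acts through a quotient of order $|\rho|<|\pi|$. By induction $\Theta(\tilde\xi)$ restricts to zero on both subgroups. So $\Theta(\tilde\xi)=0$, and $\Theta(\xi)=0$.

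If there is no such normal subgroup, then $\pi$ is cyclic, quaternion, dihedral or semidihedral. We use the known cohomology rings of these groups. For dihedral and semidihedral groups, cohomology is detected on proper subgroups. For cyclic groups of order at least $4$ and quaternion groups of order at least $16$, this holds in even degrees.

This proves (1), except for $Q_8$. An automorphism of $Q_8$ of order $3$ acts on the faithful factor as conjugation by the unitary element $(-1+\mathbf i+\mathbf j+\mathbf k)/2$. So $\Theta(\xi)$ is invariant under it. Invariant classes of even degree are detected on the center, and hence $\Theta(\xi)=0$.

In case (2), $H_j(\pi;\Z)$ vanishes for cyclic and quaternion groups. For dihedral and semidihedral groups it is killed by $2$, by the transfer to a cyclic subgroup of index $2$. It is therefore the image of $H_{j+1}(\pi)$ under $\beta$, and is generated by classes from proper subgroups.
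\end{proof}

\subsection{The signature homomorphisms}

\begin{prop}\label{milnor}
If $j>0$ is even, then $\mathcal I^s_j=0$.
\end{prop}

\begin{proof}
The class $E_8$ lifts to $\pi_0L^{\rel}$. The obstruction to realizing this lift by a map of $G$-spectra $S^{2\sigma}\to\bF^{\rel}(1)$ lies in $\pi_{-1}(S^{-2\sigma}\wedge K^{\rel})_{hG}$. By Lemma \ref{rel}, this group is $H_1(G;\pi_0K^{\rel})=0$. Multiplication by such a realization defines a map
\[
S^{2\sigma}\wedge\KR(\Zh\pi)\to N(\Zh\pi).
\]
The source has underlying homotopy in degrees $\ge2$. So the space of maps from it to a Borel complete spectrum with underlying homotopy in degrees $\le1$ is contractible. Hence our map lifts uniquely to $\bF^{\rel}(\pi)$, and its composite to $\bF(\Z\pi)$ lifts uniquely to $\bF^s(\Z\pi)$.

The same uniqueness holds for the source $S^{2\sigma}\wedge B\pi_+\wedge\KR^{\sym}(\Z)$, so the lift is compatible with assembly. On geometric fixed points, this says that $A^s([M]\times E_8)$ is the image of the symmetric signature of $M$ under a homomorphism
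\[
L^p_j(\Zh\pi)\to L^s_j(\Z\pi).
\]

Choose a map $H\Z_{(2)}\to MSO_{(2)}$ splitting the Thom class. The resulting symmetric signature $H_j(\pi;\Z)\to L^p_j(\Zh\pi)$ commutes with homomorphisms and transfers, and so it vanishes by Lemma \ref{rigid}(2). By (S1), $\mathcal I^s_j(x)$ is therefore a sum of values of $\mathcal I^s_{j-4i}$ with $0<j-4i<j$. The result follows by induction.
\end{proof}

\subsection{The Arf homomorphisms}

\begin{prop}\label{key}
Let $j\ge6$ be even, and assume that $4\mid j$ or $\alpha(j)\ge3$. Let $\iota\colon\Sigma^2H\to L$ be a map of spectra such that the stable operation $\varsigma_2\iota\colon H_j\to H_2$ is zero. Then $A^s\iota\colon H_j(\pi)\to L^s_{j+2}(\Z\pi)$ is zero.
\end{prop}

\begin{proof}
Let $n=j+2$. For a $G$-spectrum $Y$, put $U(Y)=(S^{(n-1)(\sigma-1)}\wedge Y)^G$. There is a cofiber sequence
\[
Y_h\to U(Y)\to\Sigma^{1-n}Y^{gG},
\]
where $Y_h$ is the homotopy orbit spectrum of $S^{(n-1)(\sigma-1)}\wedge Y^e$. The twist changes the action on homotopy groups by a sign. If $Y$ is Borel complete with underlying homotopy in degrees $\le k$, then $U(Y)$ has homotopy in degrees $\le k$.

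Let $\Phi(\Lambda)=\pi_1U(N(\Lambda))$. Proposition \ref{fiber} and Lemma \ref{rel} show that
\[
\pi_1U(\bF^s(\Z\pi))\subset\pi_1U(\bF(\Z\pi))=\pi_1U(\bF^{\rel}(\pi))=\Phi(\pi).
\]
The group on the left maps to $L^s_n(\Z\pi)$, compatibly with assembly.

\emph{Step 1: a cohomology theory.} Let $F_h=\bF(\Z)_h$. This spectrum has $\pi_{-2}=\Z/2$ and $\pi_{-1}=0$, and it has no lower homotopy. The group $B=\pi_0F_h$ is a finitely generated $\Z_2$-module. The composite
\[
\Sigma^{1-n}L\to\Sigma F_h\to\Sigma\tau_{\le-2}F_h=\Sigma^{-1}H
\]
is the operation $\varsigma_2$. Indeed, it factors through a $\Z$-linear map out of $\Sigma^{1-n}(\Sigma^{-2}H\Z_2)^{tG}$ which is non-zero on $\pi_{-1}$.

By hypothesis, $\iota$ therefore gives rise to a map $\Sigma^{1-j}H\to\Sigma\tau_{\ge0}F_h$. Let $U'$ be its fiber. There is a map $U'\to U(\bF(\Z))$ covering $\iota$. Define a spectrum $E$ by
\[
E^0(Y)=\pi_1(Y\wedge U')^\vee .
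\]
Its only homotopy groups in positive degrees are $\pi_1E=B^\vee$ and $\pi_jE=\Z/2$. Its $1$-connected cover $i\colon\Sigma^jH\to E$ is dual to the projection $U'\to\Sigma^{1-j}H$. Composition with the assembly map $\pi_1(B\pi_+\wedge U')\to\Phi(\pi)$ defines a homomorphism
\[
\Phi(\pi)^\vee\to E^0(B\pi_+),\qquad\xi\mapsto\hat\xi,
\]
which commutes with homomorphisms and transfers.

\emph{Step 2: an additive retraction.} Let $Z$ be the base point component of $\Omega^\infty E$. There is a fibration of infinite loop spaces
\[
K(\Z/2,j)\to Z\to K(B^\vee,1).
\]
The cohomology of the base is of finite type and is generated in degrees $1$ and $2$. We use the theorem of Milnor and Moore that a decomposable primitive element is the square of a primitive element.

The $k$-invariant is primitive of odd degree $j+1$, so it vanishes. Thus the fundamental class of the fiber gives a non-zero primitive $z\in H_j(Z)$. The group $H_{j/2}(Z)=H_{j/2}(K(B^\vee,1))$ contains no non-zero primitives, because $j/2\ge3$. So $z$ is indecomposable, and there is a primitive class $\gamma\in H^j(Z)$ with $\gamma(z)=1$. For pointed connected spaces $Y$, it defines an additive natural map
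\[
\gamma\colon\widetilde E^0(Y)\to H^j(Y)\quad\text{with}\quad\gamma\circ i=\mathrm{id}.
\]
Let $\Theta(\xi)\in H^j(\pi)$ be the value of $\gamma$ on the reduced part of $\hat\xi$.

\emph{Step 3: reduction to the group of order $2$.} Let $\lambda$ be a character of $L^s_n(\Z\pi)$. Pull it back to $\pi_1U(\bF^s(\Z\pi))$, and extend it to a character $\xi$ of $\Phi(\pi)$. Then $\hat\xi=i(y)$, where $y=\lambda A^s\iota\in H^j(\pi)$. Hence $y=\Theta(\xi)$. So it suffices to prove that $\Theta=0$. By Lemma \ref{rigid}(1), we need only check this on the characters of $\Phi(C_2)=\Phi(1)\oplus\Phi(1)$.

\emph{Step 4: the case $4\mid j$.} Here $n\equiv2$ modulo $4$. By Lemma \ref{rel}, the exact sequence
\[
\pi_{n+1}L^{\rel}\to\pi_1K^{\rel}_h\to\Phi(1)\to\pi_nL^{\rel}
\]
reads $\Z/2\to(\Z_2^\times/{\pm1})\otimes\Z/2\to\Phi(1)\to0$. The first map takes the generator of $L_0(\Z_2)$ to its discriminant. The form $x^2+xy+y^2$ has discriminant $-3$, so this map is surjective. Hence $\Phi(1)=0$.

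\emph{Step 5: the case $\alpha(j)\ge3$.} Let $\eta\in\Phi(1)^\vee$, and let $\psi\colon\pi\to\{\pm1\}$ be a homomorphism. Write $\eta_\psi$ for the pullback of $\eta$ along the associated ring map $\Zh\pi\to\Zh$. By naturality $\Theta(\eta_\psi)=c(\eta)\psi^j$, where $c(\eta)\in\Z/2$ and $\psi$ is viewed in $H^1(\pi)$. We must show that $c=0$.

Let $\rho=C_2\times C_2$, with basic characters $\psi_1,\psi_2$, and put
\[
\xi=\eta_1+\eta_{\psi_1\psi_2}-\eta_{\psi_1}-\eta_{\psi_2}.
\]
The class $\hat\xi$ vanishes at the base point. Its image in $H^1(\rho;B^\vee)$ also vanishes, because the image of the reduced part of $\hat\eta_\psi$ is additive in $\psi$. So $\hat\xi=i(y)$ for some $y\in H^j(\rho)$. The transfer from $\rho$ to $\rho\times C_2$ is zero in mod $2$ cohomology, and hence it annihilates $\hat\xi$.

The transfer of $\eta_\psi$ is $\eta'_{\psi}+\eta'_{\psi\psi_3}$. Here $\psi_3$ is the character of the new factor, and $\eta'$ is obtained from $\eta$ by the automorphism that scales forms by $2$. Applying $\Theta$ to the transfer of $\xi$, we get
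\[
c(\eta')\sum_{\psi\in H^1(\rho\times C_2)}\psi^j=0 .
\]
The sum consists of the terms of $(\psi_1+\psi_2+\psi_3)^j$ that involve all three variables. It is non-zero, because $\alpha(j)\ge3$. Thus $c(\eta')=0$, and $\eta'$ is arbitrary.
\end{proof}

To apply the proposition when $4\mid j$, we need a fact about the Steenrod algebra $\mathcal A$.

\begin{lemma}\label{steenrod}
Let $j\ge8$ be divisible by $4$. The operation $\theta=\chi(\Sq^{j-4}+\Sq^{j-5}\Sq^1)$ satisfies $\theta\Sq^2=\chi(\Sq^{j-2})$. If $\alpha(j)\ge3$, this equation also has a solution that vanishes on all $4$-dimensional classes of spaces.
\end{lemma}

\begin{proof}
The Adem relations give $\Sq^2(\Sq^{j-4}+\Sq^{j-5}\Sq^1)=\Sq^{j-2}$, and we apply $\chi$.

Now let $\alpha(j)\ge3$, and let $u$ generate the free unstable module $\mathcal F(4)$. Since $\Sq^3\Sq^2=0$, we may change $\theta$ by any element of $\mathcal A\Sq^3$. So it suffices to show that $\mathcal F(4)^j\subset\mathcal A\Sq^3u$. The quotient of $\mathcal F(4)$ by the squares is $\Sigma\mathcal F(3)$. This is zero in degree $j$, as $\alpha(j-1)\ge4$. Thus $\mathcal F(4)^j$ is spanned by the squares of the admissible monomials $w=\Sq^Iu$ of degree $j/2$ and excess at most $4$.

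The entries of $I$ are not all even, since otherwise $j/4$ would be a degree occurring in $\mathcal F(2)$, and $\alpha(j)\le2$. If $I$ ends in an odd entry, that entry is $1$ or $3$. If it does not, the bound on the excess shows that $\Sq^I$ ends in
\[
\Sq^{2m+1}\Sq^m\Sq^{m/2}\cdots\Sq^2=\Sq^{2m}\Sq^m\cdots\Sq^4\Sq^3
\]
for some power $m$ of $2$. Here we have used $\Sq^{2m+1}\Sq^m=\Sq^{2m}\Sq^{m+1}$ repeatedly. In all cases $w\in\mathcal A\Sq^1u+\mathcal A\Sq^3u$. Since $(\Sq^1u)^2=\Sq^3\Sq^3u$ and $(\Sq^3u)^2=\Sq^7\Sq^3u$, it follows that $w^2\in\mathcal A\Sq^3u$.
\end{proof}

\section{The simple obstructions}

We can now prove the two remaining theorems.

\begin{proof}[Proof of Theorem C]
Part (1) follows from Proposition \ref{odd}, Theorem B, and the vanishing of $\kappa'_j$ for odd $j\ge5$.

For (2), let $\theta$ be any solution of $\theta\Sq^2=\chi(\Sq^{j-2})$. By Proposition \ref{sq}, the map $\iota=\iota_j+\iota_4\theta_*$ satisfies $\varsigma_2\iota=0$. Proposition \ref{key} gives $\kappa^s_j=\kappa^s_4\theta_*$, and Lemma \ref{steenrod} supplies the stated solution.
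\end{proof}

\begin{proof}[Proof of Theorem A]
The $2$-local homology of a finite group is generated by that of a Sylow $2$-subgroup. So we may assume that $\pi$ is a $2$-group.

(1) For even $j$ this is Proposition \ref{milnor}. For odd $j$ we have $\mathcal I'_j=0$. The $2$-adic image of $\mathcal I^s_j$ is zero by (S1), because $E_8$ vanishes in $L_0(\Z_2)$. Now apply Proposition \ref{odd}.

(2) Let $\alpha(j)\ge3$. Suppose first that $j$ is odd. The characters of $H_2(\pi;\Z)$ are the classes in $H^3(\pi;\Z)$, so $\beta s_3=0$ by (U). Hence $\kappa^s_j=0$ by Theorem C(1).

If $4\mid j$, we have just seen that $\kappa^s_j=\kappa^s_4\theta_*$ for every solution $\theta$. By Lemma \ref{steenrod}, we can choose one for which $\theta_*$ vanishes on the homology of spaces.

If $j\equiv2$ modulo $4$, we apply Proposition \ref{key} to $\iota=\iota_j+\iota_2s_2$. This gives $\kappa^s_j=\kappa^s_2s_2$, which is zero by (U).

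(3) The homomorphisms $\kappa^s_0$ and $\kappa^s_1$ are injective \cite{HMTW}. For $j\ge2$, take the group $\pi$ of Proposition \ref{groups} with $d=j$. There are classes $a,b\in H^1(\pi)$ which satisfy no polynomial relation in degrees $\le j$, and $ab$ vanishes on all torus classes and Klein classes. We have
\[
\chi(\Sq)(ab)=\sum_{r,t\ge0}a^{2^r}b^{2^t}.
\]
If $j$ is even and $\alpha(j)\le2$, the component of degree $j$ is non-zero. So $\langle ab,s_2(x)\rangle\ne0$ for some $x\in H_j(\pi)$.

If $j=2^r+1$, then
\[
\chi(\Sq^{j-3})\Sq^1(ab)=a^{2^r}b+ab^{2^r}\ne0,
\]
so $\langle ab,\beta s_3(x)\rangle\ne0$ for some $x$. In both cases $\bar\kappa^s_j(x)\ne0$ by Theorem B.
\end{proof}

The first new codimension is already visible in a product with the Kervaire problem $K^{4k+2}\to S^{4k+2}$.

\begin{corollary}
There is a closed oriented $5$-manifold $M$ with finite fundamental group such that $M\times K^{4k+2}\to M\times S^{4k+2}$ is normally cobordant to a homotopy equivalence, but not to a simple homotopy equivalence.
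\end{corollary}

\begin{proof}
Take $\pi$ as above, with $d=6$. The class $a^4b+ab^4$ has non-zero $\Sq^1$, so it pairs non-trivially with some $x\in H_5(\pi;\Z)$. Represent $x$ by a manifold $M$. By adding copies of $S^1\times\mathbb CP^2$ over $B\pi$, we arrange that the one-dimensional component of $V^2\cap[M]$ vanishes in $H_1(\pi)$. After surgery, $\pi_1M=\pi$. By (S2), the obstruction is $\kappa^s_5(x)\ne0$, whereas $\kappa^h_5=0$.
\end{proof}

\appendix
\section{Groups with few tori and Klein bottles}

This appendix constructs the groups used in Proposition \ref{sq} and Theorem A. The construction combines the spaces of Davis and Januszkiewicz \cite{DJ} with the standard chromatic subdivision of a simplex.

\begin{prop}\label{groups}
Let $V=\Z/2\times\Z/2$. For every $d\geq1$ there are a finite $2$-group $\pi$ and a homomorphism $f\colon\pi\to V$ with the following properties. The map $f^*$ is injective on cohomology in degrees $\le d$, and $f_*\colon H_2(\pi)\to H_2(V)$ annihilates all torus classes and Klein classes.
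\end{prop}

\begin{proof}
Let $t=d2^d+1$. Let $C=C_a\sqcup C_b$ be a set of colors with $|C_a|=|C_b|=32t$. Consider the graph whose vertices are the pairs $(I,i)$ with $i\in I\subset C$ and $|I|\le d$. The color of $(I,i)$ is $i$. Two vertices $(I,i)$ and $(I',i')$ are adjacent if $i\ne i'$ and one of $I,I'$ contains the other.

This graph has no complete bipartite subgraph $K_{t,t}$. Indeed, a vertex of such a subgraph with $|I|$ maximal would have $t$ neighbors $(I',i')$ with $I'\subset I$, and there are at most $d2^d$ of these.

Let $\widetilde A$ and $A$ be the $\F_2$-vector spaces on the vertices and on the colors. The coloring defines a surjection $\widetilde A\to A$. Let $x_v\in H^1(\widetilde A)$ be the coordinate classes. Let $\Gamma$ be the central extension of $\widetilde A$ whose $k$-invariants are the products $x_ux_v$ for distinct non-adjacent vertices $u,v$. Embed $V$ in $A$ as the vectors that are constant on $C_a$ and on $C_b$, and let $\pi\subset\Gamma$ be the preimage of $V$. Let $a,b\in H^1(\pi)$ be the pullbacks of the coordinates of $V$. Then $\ell_i=\sum_{v\text{ of color }i}x_v$ restricts to $a$ for $i\in C_a$, and to $b$ for $i\in C_b$.

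\emph{Tori and Klein bottles.} Let $S\to B\pi$ be a torus or a Klein bottle with $f_*[S]\ne0$. Then one of $a^2,ab,b^2$ is non-zero on $S$. So there are disjoint sets $C',C''$ of $16t$ colors each, such that $\ell_i\ell_{i'}\ne0$ on $S$ for all $i\in C'$ and $i'\in C''$.

To each color we attach the set of values in $H^1(S)=\F_2^2$ of the classes $x_v$ of that color. There are at most $16$ such sets. Hence $t$ colors in $C'$ share a set $\Omega'$, and $t$ colors in $C''$ share a set $\Omega''$. There are $p\in\Omega'$ and $q\in\Omega''$ with $pq\ne0$. We find $t$ vertices with value $p$ and $t$ other vertices with value $q$. Each of the former is adjacent to each of the latter, since $x_ux_v=0$ for non-adjacent vertices. This is a contradiction.

\emph{Injectivity.} Let $K$ be the flag complex of the graph. In the cube with one coordinate for each vertex, let $\mathcal Z$ be the union of the faces whose free coordinates form a simplex of $K$. The group $\widetilde A$ acts on $\mathcal Z$ by reflections. The vertices of a simplex have distinct colors, so the kernel of $\widetilde A\to A$ acts freely. Let $Y$ be the quotient.

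The Borel construction $Y_{hA}\simeq\mathcal Z_{h\widetilde A}$ is the union of the coordinate products of copies of $\mathbb RP^\infty$ indexed by the simplices of $K$. The $k$-invariants of $\Gamma$ vanish on it, so its map to $B\widetilde A$ lifts to $B\Gamma$. Hence $Y_{hV}\to BV$ factors through $B\pi$. It now suffices to show that $Y_{hV}\to BV$ is surjective on homology in degrees $\le d$.

For $|I|\le d$, define a mod $2$ sum $c_I$ of simplices with color set $I$, by letting $c_\emptyset$ be the empty simplex and
\[
c_I=\sum_{J\subsetneq I}c_J*\{(I,i)\mid i\in I\setminus J\}.
\]
Deleting the vertex of color $i$ from each simplex turns $c_I$ into $c_{I\setminus i}$. Indeed, by induction the terms indexed by $J$ and $J\cup\{i\}$ cancel for $J\subsetneq I\setminus i$, and only the term $J=I\setminus i$ remains.

Let $A_I\subset A$ be spanned by $I$. The cells of the cube $[-1,1]^C$ are the pairs $(I,g)$ with $g\in A/A_I$. The cells of $Y$ are the pairs $(\tau,g)$, where $\tau$ is a simplex with color set $I$ and $g\in A/A_I$. In both complexes, the mod $2$ boundary is the sum, over the colors $i\in I$, of the two cells obtained by deleting the color $i$ and lifting $g$.

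It follows that $(I,g)\mapsto(c_I,g)$ is an $A$-equivariant, augmentation preserving chain map from the $d$-skeleton of the cube to $Y$. This skeleton is $(d-1)$-connected, so its $V$-equivariant homology maps onto $H_k(V)$ for $k\le d$. The same is then true of $Y$.
\end{proof}

\end{document}
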